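# Non-real transmission eigenvalues without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that non-real interior transmission eigenvalues exist, and make up a positive proportion of the spectrum, in media without symmetry. This holds for every constant index n ≠ 1 on every smooth convex domain. Along a sequence of frequencies, it also holds for almost every multiple of a general index on a general domain. For large classes of star-shaped media we compute the exact proportion. We also prove the Weyl law for all transmission eigenvalues with no regularity assumption on the boundary or the index.

## 1. The problem and the results

Let $D\subset\mathbb R^d$, $d\ge2$, be bounded, open and connected. Let $n\in L^\infty(D)$ be real with $\operatorname{ess\,inf}n>0$. Call $n$ *admissible* if, for some $\sigma\in\{\pm1\}$ and $\delta>0$,
$$\sigma(n-1)\ge\delta\quad\text{a.e. on the collar }\{x\in D:\operatorname{dist}(x,\partial D)<\delta\}.$$
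A *transmission eigenvalue* (TE) is a number $\lambda\in\mathbb C\setminus\{0\}$ for which
$$\Delta u+\lambda nu=0,\qquad \Delta v+\lambda v=0,\qquad u-v\in H_0^2(D)$$
has a nonzero solution in $L^2(D)^2$. Equivalently, $\lambda$ is an eigenvalue of
$$\mathcal A(u,v)=(-n^{-1}\Delta u,-\Delta v),\qquad \operatorname{dom}\mathcal A=\{u,v,\Delta u,\Delta v\in L^2,\ u-v\in H^2_0\}.$$

Let $N(r;n)$ count the TEs with $1<|\lambda|\le r^2$, and let $N_{\rm nr}(r;n)$ count the non-real ones, both with algebraic multiplicity. Let $N_+(r;n)$ count the TEs in $(1,r^2]$ with geometric multiplicity. With $\omega_d$ the volume of the unit ball, put
$$W(n)=(2\pi)^{-d}\omega_d\int_Dn^{d/2}.$$

### Previous results

Admissible indices on Lipschitz domains have discrete spectrum [S] and infinitely many real TEs; see [CGH] and the 2026 survey [CV]. The law $N\sim(W(n)+W(1))r^d$ is known for smooth media (Faierman, Robbiano, and with a remainder Petkov–Vodev [PV]). Fornerod and Nguyen [FN] proved it for $\partial D\in C^3$ and $n\in C^1(\overline D)$. For smooth $n$, Lakshtanov and Vainberg [LV] proved $\liminf r^{-d}N_+\ge|W(n)-W(1)|$.

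None of these results produces a non-real TE. Their existence for media that are not spherically stratified is a long-standing question. It is known for classes of radial media in balls [CCG, LC], and these are the examples recorded in [CV, §2.1]. Pham and Stefanov [PS] found the exact asymptotics of $N_+$ for a ball with constant index. Perturbation arguments preserve only finitely many non-real eigenvalues. I know of no earlier result giving infinitely many for general shapes.

### New results

Say that $(D,n)$ has a *smooth patch* if, near at least one boundary point, $D$ is one side of a $C^\infty$ hypersurface and $n$ is $C^\infty$ up to the boundary.

**Theorem 1 (general media).** Suppose $(D,n)$ has a smooth patch. For almost every $t>0$ such that $tn$ is admissible,
$$\limsup_{r\to\infty}r^{-d}N_{\rm nr}(r;tn)>0.$$
Moreover, among admissible indices in $C(\overline D)$, those with a non-real TE form an open dense set, and those with infinitely many form a dense $G_\delta$.

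**Theorem 2 (convex domains).** If $D$ is convex with $C^\infty$ boundary, then for **every** positive constant $n\ne1$,
$$\liminf_{r\to\infty}r^{-d}N_{\rm nr}(r;n)>0.$$

**Theorem 3 (exact proportions).** Suppose $\sigma(n-1)\ge\delta$ throughout $D$. Suppose also that $sD\subset D$ and $|n(sx)-1|\ge|n(x)-1|$ a.e. for each $0<s<1$. Then
$$N_+(r;n)\sim|W(n)-W(1)|\,r^d.$$
All positive TEs are semisimple, and
$$N_{\rm nr}(r;n)\sim2\min\{W(n),W(1)\}\,r^d,$$
in each of the following cases:

- **(a)** $n$ is a constant outside a countable set depending on $D$.
- **(b)** For some $c>0$, $|n(sx)-1|\ge|n(x)-1|+c(1-s)$ a.e. on a fixed ball $\mathcal O\subset D$, for all $s<1$ near $1$.

For example, on a convex polygon with constant index $n>1$ outside a countable set, the proportion of non-real TEs is $2/(n+1)$.

**Theorem 4 (no regularity).** For every $D$ and every admissible $n$, the TEs are discrete in $\mathbb C\setminus\{0\}$, and
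$$N(r;n)\sim(W(n)+W(1))r^d,\qquad \liminf_{r\to\infty} r^{-d}N_+(r;n)\ge|W(n)-W(1)|.$$
Only $o(r^d)$ of the TEs counted by $N$ lie outside any given sector around $(0,\infty)$.

I do not prove that the exceptional set in Theorem 1 is empty. In dimension one, exceptions do occur. For $D=(-1,1)$, $n=9$ and $\lambda=k^2$, the odd and even determinants are multiples of $\cos k\sin^3k$ and $\sin k\cos^3k$, so all TEs are real (compare [PS]).

### Method

The key idea comes from Audibert, Chesnel and Haddar [ACH]. They choose an artificial background that freezes the equation for $v$ at $\Delta v+\rho v=0$ while $\lambda$ varies. All eigenvalue crossings then have the same direction. They use this to detect eigenvalues from far-field data.

We use it to count. In the $(\rho,\lambda)$-plane the eigenvalues form increasing curves. Freezing either parameter counts their intersections with vertical or horizontal lines, and the two counts add up to the full Weyl law. The real TEs of $tn$ are the intersections with the line $\lambda=t\rho$. On average over $t$, these fall short of the full count by
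$$2\int\min(d\log\rho,\ d\log\lambda).$$
A flux estimate for the frozen problem bounds this deficit from below. Comparing the densities of real and of all eigenvalues is familiar from the radial case [LC, PS].

## 2. Quoted tools

Fix $p=d+1$. We write $\|\cdot\|_p$ for the Schatten norm and $\det_p$ for the regularized determinant.

**(T1)** On any bounded open set, the number of Dirichlet eigenvalues of $-n^{-1}\Delta$ below $r^2$ is $(W(n)+o(1))r^d$ (Birman–Solomyak, Rozenblum; see [BS]).

**(T2)** On $L^2(\mathbb R^d)$, $\|f(x)g(-i\nabla)\|_p\le C\|f\|_{L^p}\|g\|_{L^p}$. Also $\log|\det_p(I+E)|\le C\|E\|_p^p$ [Si, Theorems 4.1 and 9.2]. By [B, Theorem 1.1],
$${\det}_p((I+X)(I+E))={\det}_p(I+X)\,{\det}_p(I+E)\,e^{\operatorname{tr}R(X,E)},$$
where $R$ is a fixed noncommutative polynomial whose monomials have degree at least $p$. Setting $E=0$ shows that the monomials not containing $E$ may be dropped.

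**(T3)** For a holomorphic Fredholm family that is invertible somewhere, the total multiplicity inside a contour, defined by Jordan chains, is stable under small perturbations. For a family $I+E(z)$ with $E$ holomorphic in the Schatten class, the multiplicity is the order of the zero of $\det_p$ (Gohberg–Sigal theory [GS]).

**(T4)** Let $F_j$ be subharmonic on a connected open set and locally uniformly bounded above. Either $F_j\to-\infty$ locally uniformly, or a subsequence converges in $L^1_{\rm loc}$ to a subharmonic $F$. Along that subsequence, $\limsup F_j\le F$ everywhere [H1, Theorem 4.1.9].

**(T5)** Let $A\in C_c^\infty(\mathbb R^l\times\mathbb R^l)$, and let $\theta$ be real and smooth with $\det\theta''_{y\eta}\ne0$ on $\operatorname{supp}A$. The operator with kernel $Ae^{ik\theta}$ has $L^2$ norm $O(k^{-l/2})$, locally uniformly in parameters [H2].

We also use weak unique continuation for $\Delta+L^\infty$, analytic perturbation theory, and the elementary properties of spectral flow. Section 8 uses geometric optics at transversal reflections [T].

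## 3. A two-parameter family

Fix an admissible $n$, and decrease $\delta$ so that $\delta<\frac12\min(1,\operatorname{ess\,inf}n)$. Let $\tilde n=n$ on the collar and $\tilde n=1+\sigma\delta$ elsewhere. Throughout, $k$ is a large parameter and $L=1-k^{-2}\Delta$.

Let $\mathcal H=\{h\in L^2(D):Lh=0\}$, with orthogonal projection $\Pi$. Give $H_0^1(D)$ the norm $\|\phi\|_k^2=k^{-2}\|\nabla\phi\|^2+\|\phi\|^2$, and let $\iota:H_0^1\to L^2$ be the inclusion. For $y=(h,\phi,\psi)\in\mathcal H\oplus H_0^1\oplus H_0^1$, put $Uy=h+\phi$ and $Vy=h+\psi$. Define
$$B(a,b)=(0\oplus I\oplus-I)-U^*(1+bn)U+(1+a)V^*V.$$
This operator is bounded, and it is self-adjoint for real $a,b$.

**Lemma 1.** For $f,g\in L^2$, the equation $B(a,b)y=U^*f-V^*g$ holds if and only if $(u,v)=(Uy,Vy)$ satisfies
$$(-k^{-2}\Delta-bn)u=f,\qquad(-k^{-2}\Delta-a)v=g,\qquad u-v\in H_0^2.\tag{1}$$
Every element of $\operatorname{dom}\mathcal A$ equals $(Uy,Vy)$ for exactly one $y$.

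*Proof.* The second and third components of the equation are the two differential equations. Given these, the first component says $L(\phi-\psi)\perp\mathcal H$. Since $\|Lw\|$ is equivalent to the $H^2$ norm on $H_0^2$, we have $\mathcal H^\perp=LH_0^2$. As $L$ is injective on $H_0^1$, the first component says exactly that $\phi-\psi\in H_0^2$.

For the last claim, solve $L\psi=Lv$ in $H_0^1$, and set $h=v-\psi$ and $\phi=\psi+u-v$. Uniqueness follows from $\mathcal H\cap H_0^1=\{0\}$. ∎

We have $\frac d{dz}B(z,z)=-U^*nU+V^*V$. So Lemma 1 identifies the Jordan chains of $z\mapsto B(z,z)$ with those of $k^{-2}\mathcal A$. Likewise, $B(z,tz)$ describes the index $tn$.

For a nonzero $y\in\ker B(a,b)$, both $u$ and $v$ are nonzero. Indeed, if one vanished, the other would lie in $H_0^2$. It would then extend by zero to a compactly supported solution, contradicting unique continuation.

Call a $k$-dependent operator $K$ *negligible* if $\|K\|=O(1)$ and $\|K\|_p^p=o(k^d)$.

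**Lemma 2.** We have $\|\iota\|_p^p=O(k^d)$. For compact $D'\subset D$, the Hilbert–Schmidt norm of $1_{D'}\Pi$ is $O(e^{-ck})$. For fixed $f\in L^\infty$, the operator $\Pi f\iota$ is negligible.

*Proof.* Extension by zero and (T2), with $g(\xi)=(1+|\xi|^2/k^2)^{-1/2}$, give $\|1_E\iota\|_p^p\le C|E|k^d$ for measurable $E\subset D$.

For $h\in\mathcal H$ and $r<\operatorname{dist}(x,\partial D)$, the mean value formula reads
$$\int_{|z|<r}h(x+z)\,dz=h(x)\int_{|z|<r}e^{kz_1}dz.$$
Hence $|h(x)|\le Ce^{-ck}\|h\|$ on $D'$, which gives the second claim.

Finally, write $\Pi f\iota=\Pi1_{D'}f\iota+\Pi f1_{D\setminus D'}\iota$, and take $|D\setminus D'|$ arbitrarily small. ∎

Expanding $B$ in blocks now gives
$$B=B^0+K,\qquad B^0=\big(-\Pi(b\tilde n-a)\Pi\big)\oplus\big(I-\iota^*(1+bn)\iota\big)\oplus\big(-I+(1+a)\iota^*\iota\big),\tag{2}$$
where $K$ is negligible, locally uniformly in $(a,b)$.

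The next lemma uses interior decay at imaginary wave number, as in [S].

**Lemma 3.** $\|B(-1,-1)^{-1}\|=O(1)$ for large $k$.

*Proof.* The third component decouples and equals $-I$. On the first two components the quadratic form is
$$\|\phi\|_k^2+\int(n-1)|h+\phi|^2.$$

Suppose $\sigma=1$. By Lemma 2, up to $o(1)(\|h\|^2+\|\phi\|^2)$ this form equals
$$k^{-2}\|\nabla\phi\|^2+\int(1+n-\tilde n)|\phi|^2+\int(\tilde n-1)|h+\phi|^2.$$
Both weights are at least $\delta$, so the form is uniformly coercive.

Suppose $\sigma=-1$. The form is uniformly positive on $\{h=0\}$. By Lemma 2 it is uniformly negative on $\{\phi=0\}$. Pairing with $(-h,\phi)$ and taking real parts removes the cross terms and gives the bound. ∎

## 4. Proof of Theorem 4

### All eigenvalues

The operator $G_n=I+\iota^*(n-1)\iota$ is uniformly positive. For $z\ne0$, set
$$G(z)=\big(-z\Pi(\tilde n-1)\Pi\big)\oplus G_n\oplus(-I),\qquad X(z)=-(1+z)\big(0\oplus G_n^{-1}\iota^*n\iota\oplus\iota^*\iota\big).$$
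By (2), $G(z)^{-1}B(z,z)=I+X(z)+K'(z)$. Locally uniformly in $z\ne0$, the operator $K'$ is negligible and $\|X\|_p^p=O(k^d)$.

The operator $G_n^{-1}\iota^*n\iota$ is self-adjoint for a uniformly equivalent inner product. Its eigenvalues are $(1+\lambda_j/k^2)^{-1}$, where $\lambda_j$ are the Dirichlet eigenvalues of $-n^{-1}\Delta$. The same holds for $\iota^*\iota$ with $n=1$. Hence $(I+X)^{-1}$ is locally uniformly bounded on $\Omega=\mathbb C\setminus[0,\infty)$.

The functions
$$F_k=k^{-d}\log|{\det}_p(I+X+K')|,\qquad F_k^0=k^{-d}\log|{\det}_p(I+X)|$$
are subharmonic on $\mathbb C\setminus\{0\}$ and locally uniformly bounded above. Apply (T2) with the negligible operator $E=(I+X)^{-1}K'$. Hölder's inequality gives $\operatorname{tr}R(X,E)=o(k^d)$. Therefore
$$F_k-F_k^0\le o(1)\quad\text{locally uniformly on }\Omega.\tag{3}$$

At $z=-1$ we have $X=0$, so $F^0_k(-1)=0$. By Lemma 3, the eigenvalues $\zeta$ of $K'(-1)$ satisfy $|\zeta|\le C$ and $|1+\zeta|\ge c$. The canonical product for $\det_p$ and Weyl's inequality give
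$$|F_k(-1)|\le Ck^{-d}\sum|\zeta|^p\le Ck^{-d}\|K'(-1)\|_p^p\to0.$$
In particular the determinant is not identically zero, so the TEs are discrete and have finite multiplicity.

By (T4), every sequence $k\to\infty$ has a subsequence along which $F_k$ and $F_k^0$ converge in $L^1_{\rm loc}(\mathbb C\setminus\{0\})$. On $\Omega$ the functions $F_k^0$ are harmonic, so the difference of the limits is subharmonic there. It is nonpositive by (3), and it vanishes at $-1$ by (T4). By the maximum principle it is zero on $\Omega$, hence almost everywhere. Thus $F_k-F_k^0\to0$ in $L^1_{\rm loc}(\mathbb C\setminus\{0\})$.

Taking Laplacians and using (T1) and (T3), we obtain
$$k^{-d}\sum_{\lambda\ {\rm TE}}\delta_{\lambda/k^2}\longrightarrow(W(n)+W(1))\,d(z^{d/2})\big|_{(0,\infty)}\tag{4}$$
vaguely on $\mathbb C\setminus\{0\}$. Apply this to $\frac14<|z|\le1$ and sum over $k=r,r/2,r/4,\dots$. This proves the asymptotics of $N$ and the assertion about sectors.

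### Spectral flow

Choose $\tau_0>0$ such that $|t-1|(\|n\|_\infty+2)\le\delta/2$ whenever $|\log t|<\tau_0$. Set
$$\Sigma=\{(a,b)\in(0,\infty)^2:|\log(b/a)|<\tau_0\},\qquad \Phi(a,b)=W(n)b^{d/2}-W(1)a^{d/2}.$$
By (2), $B$ is self-adjoint and Fredholm on the convex set $\Sigma$. Let $\operatorname{sf}(P,P')$ be the net number of its eigenvalues crossing zero downward along a path from $P$ to $P'$ in $\Sigma$. This number does not depend on the path.

**Lemma 4.** Uniformly for $P,P'$ in compact subsets of $\Sigma$,
$$\operatorname{sf}(P,P')=k^d(\Phi(P')-\Phi(P))+o(k^d).$$

*Proof.* For $B^0$ this is (T1), because the first block is uniformly invertible. By homotopy invariance, it remains to show that the flow from $B^0$ to $B^0+K$ at a fixed point of $\Sigma$ is $o(k^d)$.

Fix a small $\varepsilon>0$. Let $P_\varepsilon$ be the spectral projection of $B^0$ for $[-\varepsilon,\varepsilon]$. By min–max and (T1), its rank is at most $(C\varepsilon+o(1))k^d$. Split $K=K_1+K_2$ spectrally, with $\|K_1\|\le\varepsilon$ and $\operatorname{rank}K_2\le\varepsilon^{-p}\|K\|_p^p=o(k^d)$. Follow the polygonal path
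$$B^0\ \to\ B^0+3\varepsilon P_\varepsilon\ \to\ B^0+3\varepsilon P_\varepsilon+K_1\ \to\ B^0+K.$$
The middle segment consists of invertible operators. The other two contribute at most $2\operatorname{rank}P_\varepsilon+\operatorname{rank}K_2$ in absolute value. Let $\varepsilon\to0$. ∎

Along the diagonal, $|\operatorname{sf}|$ is at most the sum of the kernel dimensions. Lemma 4 and dyadic summation give the lower bound for $N_+$. This proves Theorem 4. ∎

## 5. The frozen background

On $\ker B$, the form $\partial_bB=-U^*nU$ is negative definite and $\partial_aB=V^*V$ is positive definite. This is the monotonicity behind [ACH]. It has the following consequence.

**(M)** On vertical and horizontal lines in $\Sigma$, the points where $\ker B\neq0$ are isolated. Each contributes $\dim\ker B$ to the flow when $b$ increases or $a$ decreases.

For $a>0$, define an operator in $L^2(D,n\,dx)$ by
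$$S_a=-k^{-2}n^{-1}\Delta,\qquad\operatorname{dom}S_a=H_0^2\dotplus\{v\in L^2:\Delta v+k^2av=0\}.$$
It is self-adjoint, by von Neumann's classical construction. Indeed, $A=-\Delta-k^2a$ on $H_0^2$ is closed, symmetric and injective. Its range is closed by Rellich compactness. Its extension by zero on $\ker A^*$ is symmetric. Suppose $(Aw,u)=(w+v,f)$ for all $w\in H_0^2$ and $v\in\ker A^*$. Then $f\perp\ker A^*$, so $f=Aw'$ with $w'\in H_0^2$, and $u-w'\in\ker A^*$. So the extension is self-adjoint. Adding $k^2a$ and dividing by $k^2n$ gives $S_a$.

By Lemma 1, $b$ lies in the resolvent set of $S_a$ whenever $B(a,b)$ is invertible. So the spectrum of $S_a$ is discrete in $\{b:(a,b)\in\Sigma\}$. Let $b_j$ be its eigenvalues there, and let $u_j$ be eigenfunctions orthonormal for the weighted product $\langle\cdot,\cdot\rangle_n$. Let $v_j$ be their partners in (1), with $f=g=0$.

**Lemma 5.** Suppose there is a smooth patch. For each compact subset of $\Sigma$ there are $M,c>0$ such that, for all $(a,b)$ in it and all large $k$,
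$$\sum_{|b_j-b|\le M/k}\min(1,\|v_j\|^2)\ge ck^{d-1}.$$

*Proof. Step 1: test functions.* Take boundary normal coordinates $(x',x_d)$ in the patch, with $D=\{x_d>0\}$. For $\eta$ in a small ball about $0\in\mathbb R^{d-1}$, solve locally
$$|\nabla\theta|^2=bn,\qquad|\nabla\theta_\pm|^2=a,\qquad\theta=\theta_\pm=x'\cdot\eta\ \text{ on }x_d=0,$$
with $\partial_d\theta>0$ and $\pm\partial_d\theta_\pm>0$. These Cauchy problems are noncharacteristic, and their solutions are smooth in all parameters. Define $A_\pm(x',\eta)$ by
$$A_++A_-=1,\qquad A_+\partial_d\theta_++A_-\partial_d\theta_-=\partial_d\theta\quad\text{on }x_d=0.$$
Let $\chi$ be a real cutoff with small support, equal to $1$ at the centre of the patch. Put
$$\varphi=\chi e^{ik\theta},\qquad\tilde\varphi=\chi\sum_\pm A_\pm e^{ik\theta_\pm}.$$
These have the same Cauchy data, so $\varphi-\tilde\varphi\in H_0^2(D)$. By the eikonal equations,
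$$F:=k(-k^{-2}n^{-1}\Delta-b)\varphi=fe^{ik\theta},\qquad \tilde F:=k(-k^{-2}\Delta-a)\tilde\varphi=\sum_\pm f_\pm e^{ik\theta_\pm},$$
with amplitudes bounded in $C^\infty$. Explicitly, $nf=-2i\nabla\theta\cdot\nabla\chi-i\chi\Delta\theta-k^{-1}\Delta\chi$. This gives the flux identity
$$\operatorname{Im}\langle F,\varphi\rangle_n=-\int_D\operatorname{div}(\chi^2\nabla\theta)=\int_{\partial D}\chi^2\partial_d\theta\ge c_0>0.\tag{5}$$

*Step 2: spectral localization.* Let $P$ be the spectral projection of $S_a$ for $[b-M/k,b+M/k]$. For $\zeta\in C_c^\infty(D)$, we have $\zeta F\in H_0^2$, and the eikonal equation gives $\|(S_a-b)\zeta F\|_n\le C_\zeta/k$. Hence
$$\|(I-P)F\|_n\le\|(1-\zeta)F\|_n+C_\zeta/M.$$
Since $F$ is uniformly bounded pointwise, we can fix $\zeta$, and then $M$, so that (5) gives $\operatorname{Im}\langle PF,\varphi\rangle_n\ge c_0/2$.

*Step 3: Green's identity.* The form $\Gamma(f_1,f_2)=(-\Delta f_1,f_2)-(f_1,-\Delta f_2)$ is defined when $f_i,\Delta f_i\in L^2$. It vanishes if either argument lies in $H_0^2$. Therefore $\Gamma(\varphi,u_j)=\Gamma(\tilde\varphi,v_j)$. Dividing by $k$,
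$$e_j(\eta):=\langle F,u_j\rangle_n+k(b-b_j)\langle\varphi,u_j\rangle_n=(\tilde F,v_j).\tag{6}$$
From now on, $j$ ranges over $|b_j-b|\le M/k$. Since $b-b_j$ is real,
$$\frac{c_0}2\le\operatorname{Im}\sum_je_j\overline{\langle\varphi,u_j\rangle_n}\le\|\varphi\|_n\Big(\sum_j|e_j|^2\Big)^{1/2}.\tag{7}$$

The mixed Hessians of the three phases in $(x',\eta)$ are close to the identity. Apply (T5) on each slice $x_d=\text{const}$ to both expressions in (6), and use Cauchy–Schwarz in $x_d$. This gives
$$\int|e_j|^2d\eta\le C_Mk^{1-d}\min(1,\|v_j\|^2).$$
Squaring (7) and integrating in $\eta$ proves the lemma. ∎

## 6. Proof of Theorem 1

### The eigenvalue curves

Let $\mu=\dim\ker B$ and $Z=\{P\in\Sigma:\mu(P)>0\}$. Locally, a Schur complement reduces $B$ to a real-analytic Hermitian matrix. By (M), its determinant is not identically zero. So $Z$ is a real-analytic set of dimension at most one.

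After deleting a countable set, $Z$ is therefore a countable disjoint union of analytic arcs, on each of which $\mu$ is constant. Along such an arc every kernel vector extends to a smooth family of kernel vectors. Differentiating $By=0$ and pairing with $y$ gives
$$\|v\|^2\,da=\|u\|_n^2\,db.$$
Put $\alpha=\log a$, $\beta=\log b$ and $\tau=\beta-\alpha$. The arc has slope
$$s=\frac{d\beta}{d\alpha}=\frac{a\|v\|^2}{b\|u\|_n^2}\in(0,\infty),\tag{8}$$
and this formula holds for every nonzero kernel vector.

**Lemma 6.** For all but countably many $t$ such that $tn$ is admissible, every positive TE of $tn$ is semisimple. No smooth patch is needed.

*Proof.* The set of admissible $t$ is open. Replacing $n$ by $t_0n$, it suffices to treat $|\log t|<\tau_0$. An analytic function on an arc has countably many critical values. So for all but countably many $t$, the line $b=ta$ avoids the deleted points and meets the arcs only where $s\ne1$.

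A Jordan chain of length two starting at $y$ would force $\langle(\partial_a+t\partial_b)B\,y,y\rangle=0$. By (8), this means $s=1$. ∎

### Counting intersections

As in Lemma 6, we may assume that $n$ is admissible and consider only $t=e^\tau$ with $|\tau|<\tau_0/2$. Fix an open interval $J$ of such $\tau$. Let
$$\mathcal R=\{\tfrac14<a<1,\ \tau\in J\}.$$
Let $R_k(\tau)$ count the TEs of $e^\tau n$ in $(k^2/4,k^2)$, with geometric multiplicity.

Orient the arcs by increasing $\alpha$. The one-dimensional area formula and the identity $|s-1|=1+s-2\min(1,s)$ give
$$\int_JR_k\,d\tau=\int_{Z\cap\mathcal R}\mu\,|d\beta-d\alpha|=\int_{Z\cap\mathcal R}\mu\,(d\alpha+d\beta)-2\int_{Z\cap\mathcal R}\mu\min(1,s)\,d\alpha.\tag{9}$$

By the area formula again, $\int\mu\,d\alpha$ integrates the number of intersections with vertical segments, and $\int\mu\,d\beta$ does the same for horizontal segments. By (M) and Lemma 4, the first term on the right of (9) is at most
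$$k^d\iint_{\mathcal R}(\partial_\beta-\partial_\alpha)\Phi\,d\alpha\,d\beta+o(k^d)=k^d\int_J\mathcal W(\tau)\,d\tau+o(k^d),$$
where
$$\mathcal W(\tau)=(1-2^{-d})\big(W(e^\tau n)+W(1)\big).$$

For large $k$, each vertical segment of $\mathcal R$ contains at least $c|J|k$ disjoint windows of the kind in Lemma 5. At the point $(a,b_j)$ the slope is $a\|v_j\|^2/b_j$. So the subtracted term in (9) is at least $c_1|J|k^d$, with $c_1>0$ independent of $J$.

Let $k\to\infty$ through the integers. Fatou's lemma gives
$$\int_J\liminf_kk^{-d}R_k\,d\tau\le\int_J(\mathcal W-c_1)\,d\tau.$$
Since $J$ is arbitrary, $\liminf_k k^{-d}R_k(\tau)\le\mathcal W(\tau)-c_1$ for almost every $\tau$.

By Lemma 6, $R_k(\tau)$ is also the algebraic count for almost every $\tau$. By (4), the annulus $k^2/4<|\lambda|<k^2$ contains $(\mathcal W(\tau)+o(1))k^d$ TEs, of which $o(k^d)$ are negative. Hence $\limsup k^{-d}N_{\rm nr}(k;e^\tau n)\ge c_1$ for almost every $\tau$.

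Finally, $B$ depends norm-continuously on $n\in L^\infty$. By (T3), having at least $l$ non-real TEs is an open condition. It is dense among admissible indices in $C(\overline D)$: approximate by a smooth index, then multiply by a suitable $t$ near $1$. Baire's theorem completes the proof. ∎

## 7. Proof of Theorem 3

We use a two-parameter version of the fourth-order form of [CGH]. For $(\rho,\lambda)\in\Sigma$, the function $q=\lambda n-\rho$ has sign $\sigma$ and is bounded away from zero. For $w\in H_0^2$, put
$$\begin{aligned}Q_{\rho,\lambda}(w)&=\int\frac{|(\Delta+\rho)w|^2}{|q|}+\sigma((\Delta+\rho)w,w)\\&=\int\frac{|(\Delta+\lambda n)w|^2}{|q|}-\sigma((\Delta+\lambda n)w,w).\end{aligned}$$
This is an analytic family of closed semibounded forms in $L^2$ with compact resolvent.

Set $u=-q^{-1}(\Delta+\rho)w$ and $v=u-w$. Then $Q(w,w')=-\sigma(u,(\Delta+\lambda n)w')$. So the map $w\mapsto(u,v)$ identifies $\ker Q_{\rho,\lambda}$ with $\ker B(\rho/k^2,\lambda/k^2)$. The two expressions for $Q$ give
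$$\partial_\lambda Q(w)=-\sigma\|u\|_n^2,\qquad\partial_\rho Q(w)=\sigma\|v\|^2.\tag{10}$$
Join two points of $\Sigma\setminus Z$ by horizontal and vertical segments with corners outside $Z$. Comparing (10) with (M) shows that the Morse index of $Q_{k^2a,k^2b}$ changes by $\sigma\cdot\operatorname{sf}$.

**Monotonicity on the diagonal.** Let $\epsilon_1(\lambda)\le\epsilon_2(\lambda)\le\cdots$ be the eigenvalues of
$$\mathfrak q_\lambda(w)=\lambda^{-1}Q_{\lambda,\lambda}(w)=\int\frac{|\lambda^{-1}\Delta w+w|^2}{|n-1|}+\sigma\big(\|w\|^2-\lambda^{-1}\|\nabla w\|^2\big).$$
For $0<s<1$, the function $w_s(x)=s^{-d/2}w(x/s)$, extended by zero, lies in $H_0^2(D)$ and has the same $L^2$ norm as $w$. A change of variables gives
$$\mathfrak q_{\lambda/s^2}(w_s)=\mathfrak q_\lambda(w)-\int\Big(\frac1{|n(x)-1|}-\frac1{|n(sx)-1|}\Big)|\lambda^{-1}\Delta w+w|^2\le\mathfrak q_\lambda(w).\tag{11}$$
By min–max, each $\epsilon_j$ is nonincreasing. By discreteness of the TEs, it vanishes at most once. So each positive TE raises the Morse index by exactly its geometric multiplicity. Lemma 4 and dyadic summation give the asymptotics of $N_+$.

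If all positive TEs are semisimple, subtracting this from Theorem 4 gives the asymptotics of $N_{\rm nr}$. In case (a), semisimplicity is Lemma 6.

**Case (b).** Fix a positive TE $\lambda$. Let $E$ be the finite-dimensional nonpositive spectral subspace of $\mathfrak q_\lambda$. For $w\in E$ and $s$ near $1$, (11) gives
$$\mathfrak q_{\lambda/s^2}(w_s)\le(1-s)\Big[\mathfrak q_\lambda(w)-c\int_{\mathcal O}|u|^2\Big].$$
The bracket is negative definite on $E$. Indeed, if it vanishes, then $w\in\ker\mathfrak q_\lambda$ and $u=0$ on $\mathcal O$, so $w=0$ by unique continuation.

By min–max, every $\epsilon_j$ vanishing at $\lambda$ has a strictly negative right derivative. These derivatives are the eigenvalues of $\partial_\lambda\mathfrak q_\lambda$ restricted to the kernel. By (10), $\|u\|_n^2\ne\|v\|^2$ for every eigenvector. As in Lemma 6, this excludes Jordan chains of length two. ∎

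## 8. Proof of Theorem 2

Exchanging $u$ and $v$ replaces $(n,\lambda)$ by $(1/n,n\lambda)$. So we may assume $n=m^2$ with $m>1$. Take $0\in D$, so that $x\cdot\nu>0$ on $\partial D$, where $\nu$ is the outer normal.

### Step 1. Jordan blocks

Let $\lambda>0$ be a TE. Generalized eigenfunctions are smooth on $\overline D$, by induction along a chain. Indeed, $w=u-v\in H_0^2$ has $(\Delta+\lambda)(\Delta+n\lambda)w$ smooth, so $w$ is smooth. Also $\lambda(n-1)u+(\Delta+\lambda)w$ is smooth, so $u$ and $v$ are smooth.

In this section $y$ denotes a pair $(u,v)$. The operator $\mathcal A$ is symmetric for the form $[y,y']=n(u,u')-(v,v')$. Let $\Lambda=x\cdot\nabla+d/2$. For smooth pairs in $\operatorname{dom}\mathcal A$,
$$[\Lambda y,y']+[y,\Lambda y']=\mathfrak b(y,y'):=(n-1)\int_{\partial D}(x\cdot\nu)\,v\overline{v'},\qquad \operatorname{Re}[\mathcal Ay,\Lambda y]=[\mathcal Ay,y].\tag{12}$$
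The first identity is the divergence theorem. The second is Rellich's identity: $\operatorname{Re}(-\Delta f,\Lambda f-f)$ depends only on the Cauchy data of $f$, and these agree for $u$ and $v$.

For an eigenvector, (12) gives $2[y,y]=\mathfrak b(y,y)$. Let $E^0_\lambda$ be the space of eigenvectors with $v|_{\partial D}=0$. We claim that
$$\text{algebraic multiplicity}\le\text{geometric multiplicity}+2\dim E^0_\lambda.\tag{13}$$
For the ball, this pattern was found by explicit calculation in [PS].

If $y_0$ starts a chain of length at least two, then $[y_0,y_0]=0$, so $y_0\in E_\lambda^0$. It therefore suffices to exclude a chain $y_0,\dots,y_3$ with $(\mathcal A-\lambda)y_j=y_{j-1}$.

For such a chain, $w_0=u_0-v_0$ has zero Cauchy data, and $\Delta w_0=0$ on $\partial D$. So all second derivatives of $w_0$ vanish on $\partial D$, and $\Lambda y_0\in\operatorname{dom}\mathcal A$. Moreover $(\mathcal A-\lambda)\Lambda y_0=2\lambda y_0$.

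The vector $y_1=(\mathcal A-\lambda)^2y_3$ is $[\cdot,\cdot]$-orthogonal to $\ker(\mathcal A-\lambda)^2$, which contains $y_0$, $y_1$ and $\Lambda y_0$. The first identity in (12) then gives $[y_0,\Lambda y_1]=0$. The second, applied to $y_1$, gives $\mathfrak b(y_1,y_1)=0$. So $v_1$ vanishes on $\partial D$, and
$$\|v_0\|^2=((-\Delta-\lambda)v_1,v_0)=0.$$
This contradiction proves (13).

Choose a real orthonormal basis of Dirichlet eigenfunctions, $-\Delta v_j=k_j^2v_j$, containing a basis of the $v$-components of each $E^0_\lambda$. Call the corresponding indices *singular* and the others *regular*. For singular $j$, the partner $u_j$ is a Dirichlet eigenfunction of frequency $mk_j$ with the same normal derivative as $v_j$. The functions $mu_j$ are orthonormal, because $[\cdot,\cdot]$ vanishes on each $E_\lambda^0$.

By (13), (T1), Theorem 4 and the first assertion of Theorem 3,
$$N_{\rm nr}(r;n)\ge2\,\#\{j\text{ regular}:k_j\le r\}-o(r^d).\tag{14}$$
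It remains to show that the regular indices have positive lower density.

### Step 2. Two travel times that do not match

For $x\in\partial D$ and a tangent vector $\xi$ with $|\xi|<1$, consider the unit-speed billiard orbit leaving $x$ with tangential velocity $\xi$. Let $T_l(x,\xi)$ be the time of its $l$-th reflection, with $T_0=0$. By convexity, all reflections are transversal and each $T_l$ is continuous. Put
$$T(x,\xi)=m\,T_1(x,\xi/m),$$
the crossing time of the corresponding ray of speed $1/m$.

There are $x_1$, $\xi$ and $l$ with $T_{l-1}<T<T_l$ at $(x_1,\xi)$. To see this, note that $T_l\to\infty$ almost everywhere, by Poincaré recurrence. The second fundamental form is positive definite on a nonempty open subset of $\partial D$. Choose $x_1$ in this subset, $\xi_0\ne0$ and $l$ such that $T_l>T$ at $(x_1,\xi_0)$.

Now increase $|\xi|$ to $1$ in the direction of $\xi_0$. Then $T_l\to0$ by strict convexity at $x_1$, while $T$ stays bounded below. Just before the first point where $T_l=T$, we have $T_{l-1}<T<T_l$.

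Fix this orbit. Choose $\varepsilon>0$ such that its distance from $\partial D$ at time $T+\varepsilon$ exceeds $4\varepsilon$.

### Step 3. Waves that excite only regular modes

From now on $t$ denotes time. Let $\omega_0$ be the inward unit vector at $x_1$ with tangential part $\xi/m$. For unit vectors $\omega$ near $\omega_0$ and for $\kappa\in[1,2]$, put
$$\Psi(t,x)=\chi(x-t\omega/m)\,e^{ik\kappa(m\omega\cdot x-t)}.$$
Here $\chi$ is a cutoff with small support and $\chi(x_1)=1$. On $\overline D$, the function $\Psi$ is supported in a bounded time interval. Direct differentiation gives $(m^2\partial_t^2-\Delta)\Psi=O(1)$. Define
$$c_j^\pm=\int_{\mathbb R}\int_{\partial D}\Psi\,\partial_\nu v_j\,e^{\pm ik_jt}\,dS\,dt.$$

For singular $j$, Green's formula gives
$$c_j^\pm=\int_{\mathbb R}\int_D(m^2\partial_t^2-\Delta)\Psi\cdot u_je^{\pm ik_jt}\,dx\,dt.$$
By Bessel's inequality, $\sum_{j\text{ singular}}|c_j^\pm|^2=O(1)$.

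For every $j$, Rellich's identity gives $\|\partial_\nu v_j\|_{L^2(\partial D)}\le Ck_j$. Integration by parts in $t$ then gives $|c_j^\pm|\le C_Mk_j(1+|k\kappa\mp k_j|)^{-M}$ for every $M$. Hence
$$\sum_{j,\pm}|c_j^\pm|^2=\sum_{j\text{ regular},\ k_j\le3k}|c_j^+|^2+O(1).\tag{15}$$

Let $Y$ solve $(\partial_t^2-\Delta)Y=0$ in $D$, with $Y=\Psi$ on $\partial D$ and $Y=0$ in the distant past. Its coefficients $Y_j=(Y,v_j)$ satisfy
$$Y_j''+k_j^2Y_j=-\int_{\partial D}\Psi\,\partial_\nu v_j.$$
Once the boundary data have ended, the energy $\|\partial_tY\|^2+\|\nabla Y\|^2$ is therefore half the left side of (15).

We show that this energy is at least $ck^2$. Take $\operatorname{supp}\chi$ and the range of $\omega$ small enough. By convexity, the boundary trace of $\Psi$ splits into a part supported near $(0,x_1)$ and a part supported in $|t-T|<\varepsilon$. On both supports $\omega\cdot\nu\ne0$. Write $Y=Y^{(1)}+Y^{(2)}$ accordingly, and consider the time $T+\varepsilon$.

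- By finite propagation speed, $Y^{(2)}$ is supported within distance $2\varepsilon$ of $\partial D$.
- The data for $Y^{(1)}$ lie in the hyperbolic region, since $m\omega_{\rm tan}$ is close to $\xi$ and $|\xi|<1$. By geometric optics, up to an error of energy $O(k^{-\infty})$, $Y^{(1)}$ is a WKB wave with nonzero leading amplitude and energy comparable to $k^2$. It is carried by the transversally reflected rays launched from the support of the data with tangential velocity $m\omega_{\rm tan}$. These rays stay close to the orbit of Step 2, so at time $T+\varepsilon$ they are farther than $3\varepsilon$ from $\partial D$.

The two waves are thus separated up to a negligible error, and the energy bound follows. By (15) and Fatou's lemma, for large $k$,
$$\iint\sum_{j\text{ regular},\ k_j\le3k}|c_j^+|^2\,d\kappa\,d\omega\ge ck^2.\tag{16}$$

Finally, the differential of the phase on $\mathbb R\times\partial D$ is $(-\kappa,m\kappa\omega_{\rm tan})$. As a function of $(\kappa,\omega)$ it is a local diffeomorphism, because $\omega\cdot\nu\ne0$. So (T5), in dimension $d$, gives
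$$\iint|c_j^+|^2\,d\kappa\,d\omega\le Ck^{-d}\|\partial_\nu v_j\|_{L^2(\partial D)}^2\le Ck^{2-d}\qquad(k_j\le3k).$$
Comparing with (16), there are at least $ck^d$ regular indices with $k_j\le3k$. Together with (14), this proves Theorem 2. ∎

## References

- [ACH] L. Audibert, L. Chesnel, H. Haddar, *Inside-outside duality with artificial backgrounds*, arXiv:1904.05195.
- [B] T. Britz, A. Carey, F. Gesztesy, R. Nichols, F. Sukochev, D. Zanin, *The product formula for regularized Fredholm determinants*, arXiv:2007.12834.
- [BS] M. Birman, M. Solomyak, *Quantitative Analysis in Sobolev Imbedding Theorems and Applications to Spectral Theory*, AMS, 1980.
- [CCG] F. Cakoni, D. Colton, D. Gintides, *The interior transmission eigenvalue problem*, SIAM J. Math. Anal. 42 (2010).
- [CGH] F. Cakoni, D. Gintides, H. Haddar, *The existence of an infinite discrete set of transmission eigenvalues*, SIAM J. Math. Anal. 42 (2010).
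- [CV] F. Cakoni, M. Vogelius, *Transmission eigenvalues and non-scattering*, arXiv:2602.06250.
- [FN] J. Fornerod, H.-M. Nguyen, *The Weyl law of transmission eigenvalues and the completeness of generalized transmission eigenfunctions without complementing conditions*, SIAM J. Math. Anal. 55 (2023).
- [GS] I. Gohberg, E. Sigal, *An operator generalization of the logarithmic residue theorem and the theorem of Rouché*, Math. USSR-Sb. 13 (1971).
- [H1] L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, Springer.
- [H2] L. Hörmander, *Oscillatory integrals and multipliers on $FL^p$*, Ark. Mat. 11 (1973).
- [LC] Y.-J. Leung, D. Colton, *Complex transmission eigenvalues for spherically stratified media*, Inverse Problems 28 (2012), 075005.
- [LV] E. Lakshtanov, B. Vainberg, *Sharp Weyl law for signed counting function of positive interior transmission eigenvalues*, arXiv:1401.6213.
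- [PS] H. Pham, P. Stefanov, *Weyl asymptotics of the transmission eigenvalues for a constant index of refraction*, arXiv:1309.3616.
- [PV] V. Petkov, G. Vodev, *Asymptotics of the number of the interior transmission eigenvalues*, arXiv:1403.3949.
- [S] J. Sylvester, *Discreteness of transmission eigenvalues via upper triangular compact operators*, SIAM J. Math. Anal. 44 (2012).
- [Si] B. Simon, *Trace Ideals and Their Applications*, 2nd ed., AMS, 2005.
- [T] M. Taylor, *Pseudodifferential Operators*, Princeton, 1981, Chapters VIII–IX.
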